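\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=85pt]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\AVR}{\mathrm{AVR}}
\newcommand{\E}{\mathcal E}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Cheng-type comparison for the spectral density and absolutely continuous spectrum under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the absolutely continuous part of the Laplacian on every complete manifold of dimension at least two with nonnegative Ricci curvature and Euclidean volume growth: it is unitarily equivalent to the Euclidean Laplacian. Neither curvature decay nor an asymptotic model is assumed. The result comes from a sharp lower bound on the logarithmic integral of the spectral density, which we prove on $\RCD(0,N)$ spaces by localization along a distance function. Equality holds only on cones. We also show that the absolutely continuous spectrum is $[0,\infty)$ when the volume grows linearly.
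\end{abstract}

\tableofcontents

\section{Introduction}

On a complete non-compact Riemannian manifold, a basic problem of spectral theory is to decide how the curvature constrains the spectrum of the Laplacian, both as a set and in its type. The type governs the long-time behaviour of waves: absolutely continuous spectrum corresponds to states that escape to infinity, and point spectrum to states that stay confined. For nonnegative Ricci curvature the set is known. Following work of Cheng \cite{Cheng} and Donnelly \cite{Don81,Don97}, Wang \cite{Wang} proved that it is always $[0,\infty)$; see also \cite{LZ}. This says nothing on the type, since an operator with spectrum $[0,\infty)$ can have a basis of eigenvectors. Whether nonnegative curvature forces continuous spectrum is an old question associated with Yau; see \cite{EF,DG} and the survey \cite{Don10}.

The aim of this article is to determine the absolutely continuous spectrum when the volume growth is the largest, or the smallest, that nonnegative Ricci curvature allows.

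\begin{theorem}\label{th:main}
Let $(M,g)$ be a complete, connected, non-compact Riemannian manifold of dimension $n\ge2$ with $\mathrm{Ric}\ge0$.
\begin{enumerate}
\item If $\lim_{r\to\infty}r^{-n}\mathrm{vol}(B(x_0,r))>0$, then the absolutely continuous part of $-\Delta$ is unitarily equivalent to $-\Delta_{\R^n}$. That is, it has spectrum $[0,\infty)$ and infinite multiplicity almost everywhere.
\item If $\liminf_{r\to\infty}r^{-1}\mathrm{vol}(B(x_0,r))<\infty$, then the absolutely continuous spectrum of $-\Delta$ is $[0,\infty)$.
\end{enumerate}
\end{theorem}

We work throughout in $\RCD(0,N)$ spaces, which have nonnegative Ricci curvature and dimension at most $N$ in a synthetic sense. Behind the first statement is a comparison theorem. Let $\AVR$ be the asymptotic volume ratio \eqref{eq:AVR}. Let $w_{x_0,r_0}$ be the density of the absolutely continuous part of the spectral measure of $\sqrt{-\Delta}$ at the indicator function of $B(x_0,r_0)$, and let $w_{N,r_0}$ be its Euclidean counterpart \eqref{eq:w0}.

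\begin{theorem}\label{th:comp}
Let $(X,\sfd,\mm)$ be an $\RCD(0,N)$ space, $N\in(1,\infty)$, with $\AVR>0$. For all $x_0\in X$ and $r_0,\kappa>0$,
\begin{equation}\label{eq:comp}
\frac{2\kappa}{\pi}\int_0^\infty\log\frac{w_{x_0,r_0}(s)}{w_{N,r_0}(s)}\,\frac{\mathrm ds}{s^2+\kappa^2}\ \ge\ \log\AVR .
\end{equation}
In particular $w_{x_0,r_0}(s)>0$ for almost every $s>0$.
\end{theorem}

Equality holds exactly when $X$ is a cone with vertex $x_0$ (Theorem \ref{th:rigid}). The two parts of Theorem \ref{th:main} are special cases of Theorems \ref{th:mult} and \ref{th:linear}. Some examples and a uniform lower bound on the spectral measure are given in Section \ref{sec:appl}.

Our starting point is the proof of Cheng's eigenvalue comparison on metric measure spaces by De Luca, De Ponti, Mondino and Tomasiello \cite{DDMT}. They compose a decreasing solution of the one-dimensional model problem with a distance function, and verify the resulting inequality on each ray of the localization \cite{CM17,CM20}. One of their applications is that the essential spectrum meets a given interval. We apply the same scheme to the model resolvent instead of the model eigenfunction, and obtain an elliptic counterpart of the heat kernel comparison of Cheeger and Yau \cite{CY}. It shows that the resolvent at a negative energy decays as slowly as an energy estimate permits. Subharmonicity then transfers this information to almost every positive energy.

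The idea of this last step comes from the theory of Schr\"odinger operators. Logarithmic integrals of the spectral density were used by Deift and Killip \cite{DK} in one dimension. Denisov \cite{Den04,Den06} bounded them in higher dimension through the subharmonicity of the amplitude of the Green function; see also \cite{LNS}, and \cite{BD} for the link with wave fronts. Here we give a version that needs no asymptotic expansion of the Green function and no unperturbed operator (Theorem \ref{th:crit}). The Ricci bound then supplies the required lower bound on the amplitude.

The earlier results on absolutely continuous spectrum of manifolds that we know of assume more than a Ricci bound and a volume growth rate. They require control of the Hessian of an exhaustion function \cite{Don99,Kum,IS}, or closeness to a reference metric \cite{GT}. Under those stronger hypotheses the singular spectrum can often be controlled as well. We make no claim about it, so the question of purely continuous spectrum is not answered here, and we do not treat intermediate volume growth. To the best of our knowledge, under the hypotheses of Theorem \ref{th:main} it was not known that there is any absolutely continuous spectrum.

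\section{Preliminaries}

\subsection{Metric measure spaces}

Throughout, $(X,\sfd,\mm)$ is a non-compact $\RCD(0,N)$ space with $N\in(1,\infty)$ and $\operatorname{supp}\mm=X$; see \cite{AGS,Gigli} for the definition and the calculus. A complete $n$-manifold with $\mathrm{Ric}\ge0$ and its volume measure is an example, with $N=n$. The space $X$ is proper and geodesic. We write $\sfd_y=\sfd(y,\cdot)$ and $\omega_N=\pi^{N/2}/\Gamma(N/2+1)$. By the Bishop--Gromov inequality, $r^{-N}\mm(B(x_0,r))$ is nonincreasing, and
\begin{equation}\label{eq:AVR}
\AVR:=\lim_{r\to\infty}\frac{\mm(B(x_0,r))}{\omega_Nr^N}
\end{equation}
does not depend on $x_0$. We use the following known facts.
\begin{enumerate}
\item[(F1)] The slope of a Lipschitz function equals its minimal weak upper gradient $\mm$-a.e.\ \cite{Cheeger}. Lipschitz functions with bounded support are dense in $W^{1,2}(X)$ \cite{AGS}.
\item[(F2)] Geodesics in $X$ do not branch \cite{Deng}.
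\item[(F3)] $X$ has a constant essential dimension $n\in[1,N]$, and $\mm\ll\mathcal H^n$ \cite{BS}. Thus geodesic segments are $\mm$-negligible if $n\ge2$.
\item[(F4)] At each positive time, the heat kernel is bounded below by a positive constant on bounded subsets of $X\times X$ \cite{JLZ}.
\end{enumerate}

Given $x_0\in X$ and $\delta>0$, define the finite measure
\[
\mu_\delta:=\frac{2\delta}{N\omega_N}\,e^{-2\delta\sfd_{x_0}}(1+\sfd_{x_0})^{1-N}\,\mm .
\]

\begin{lemma}\label{lem:abel}
We have $\mu_\delta(X)\to\AVR$ as $\delta\downarrow0$. For every Borel set $T$,
\[
\limsup_{\delta\downarrow0}\mu_\delta(T)\le\limsup_{r\to\infty}\frac{\mm(T\cap B(x_0,r))}{\omega_Nr^N}.
\]
In particular, $\mu_\delta(T)\to0$ if $T$ is bounded.
\end{lemma}

\begin{proof}
Let $g_\delta(t)=2\delta e^{-2\delta t}(1+t)^{1-N}$. By Fubini's theorem,
\[
\mu_\delta(T)=\frac1N\int_0^\infty\frac{\mm(T\cap B(x_0,t))}{\omega_Nt^N}\,\big(-g_\delta'(t)\big)t^N\dd t .
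\]
The positive weight $-g_\delta'(t)t^N/N$ has total mass $\int_0^\infty g_\delta t^{N-1}\dd t\to1$, and bounded intervals contribute $O(\delta)$ to the integral above. Both claims follow.
\end{proof}

\subsection{Laplacian and spectral measures}

Functions are complex valued, and $\langle u,v\rangle=\int u\bar v\dd\mm$. The operator $H=-\Delta\ge0$ is the self-adjoint operator of the form $\E(u,v)=\int\nabla u\cdot\nabla\bar v\dd\mm$ on $W^{1,2}(X)$. For $f\in L^2(X)$, let $\sigma_f$ be the spectral measure of $\sqrt H$ at $f$, and let $w_f$ be the density of its absolutely continuous part, extended evenly to $\R$. Thus $w_{x_0,r_0}=w_f$ for $f=\chi_{B(x_0,r_0)}$. If $w_f>0$ a.e.\ for some $f$, then the absolutely continuous spectrum of $H$ is $[0,\infty)$.

For $k=\xi+i\eta$ with $\eta>0$, set
\begin{equation}\label{eq:P}
P_f(k):=\Im\big(k\langle(H-k^2)^{-1}f,f\rangle\big)
=\frac12\int\Big(\frac{\eta}{|s-k|^2}+\frac{\eta}{|s+k|^2}\Big)\dd\sigma_f(s).
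\end{equation}
This function is harmonic and satisfies $0\le P_f(k)\le\|f\|_2^2/\eta$. By Fatou's theorem on Poisson integrals, $P_f(\xi+i\varepsilon)\to\frac\pi2w_f(\xi)$ as $\varepsilon\downarrow0$, for a.e.\ $\xi$.

Given $f_1,\dots,f_M\in L^2(X)$, polarization gives nonnegative Hermitian matrices $\mathbf P(k)$ and $\mathbf W(\xi)$ with
\[
c^*\mathbf P(k)c=P_{\sum c_jf_j}(k),\qquad c^*\mathbf W(\xi)c=w_{\sum c_jf_j}(\xi),\qquad c\in\mathbb C^M .
\]
Again $\mathbf P(\xi+i\varepsilon)\to\frac\pi2\mathbf W(\xi)$ a.e. In a direct integral representation of the absolutely continuous part of $\sqrt H$, the matrix $\mathbf W(s)$ is the Gram matrix of the components of the $f_j$ in the fibre over $s$. Hence the multiplicity at $s$ is at least $\operatorname{rank}\mathbf W(s)$, for a.e.\ $s>0$.

We denote the harmonic measure of the upper half-plane at $i\kappa$ by
\[
\mathrm d\varpi_\kappa(\xi)=\frac\kappa\pi\,\frac{\mathrm d\xi}{\xi^2+\kappa^2}.
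\]

\subsection{The one dimensional model}

The model space is $[0,\infty)$ with the measure $N\omega_Nt^{N-1}\dd t$. Let $J,I,K$ denote the usual Bessel functions \cite{Watson}, and let $\nu=N/2-1$. The Hankel transform of order $\nu$ diagonalizes the model Laplacian, and $\int_0^{r_0}J_\nu(st)t^{\nu+1}\dd t=r_0^{\nu+1}J_{\nu+1}(r_0s)/s$. So the spectral measure at $\chi_{[0,r_0)}$ is $w_{N,r_0}(s)\dd s$, where
\begin{equation}\label{eq:w0}
w_{N,r_0}(s):=N\omega_Nr_0^N\,\frac{J_{N/2}(r_0|s|)^2}{|s|}.
\end{equation}
For $\kappa,r_0>0$ define
\begin{equation}\label{eq:phi}
\varphi(t)=\varphi_{\kappa,r_0}(t):=
\begin{cases}
\kappa^{-2}-\kappa^{-1}r_0^{N/2}K_{N/2}(\kappa r_0)\,t^{-\nu}I_\nu(\kappa t),&t\le r_0,\\[2pt]
\kappa^{-1}r_0^{N/2}I_{N/2}(\kappa r_0)\,t^{-\nu}K_\nu(\kappa t),&t\ge r_0,
\end{cases}
\end{equation}
and
\[
\Lambda_{\kappa,r_0}:=\frac{\pi}{2\kappa}\,N\omega_Nr_0^N\,I_{N/2}(\kappa r_0)^2e^{-2\kappa r_0}.
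\]

\begin{proposition}\label{prop:model}
\begin{enumerate}
\item The function $\varphi$ is positive and $C^1$ on $[0,\infty)$, with $\varphi'(0)=0$ and $\varphi'<0$ on $(0,\infty)$. Both $\varphi$ and $\varphi'$ decay exponentially, and
\begin{equation}\label{eq:ode}
-t^{1-N}(t^{N-1}\varphi')'+\kappa^2\varphi=\chi_{[0,r_0)}\qquad\text{for }t\ne0,r_0 .
\end{equation}
\item $N\omega_N\kappa^2\,t^{N-1}e^{2\kappa(t-r_0)}\varphi(t)^2\to\Lambda_{\kappa,r_0}$ as $t\to\infty$.
\item $\int_\R\log\big(\frac\pi2w_{N,r_0}\big)\dd\varpi_\kappa=\log\Lambda_{\kappa,r_0}$.
\item $\kappa^2\Lambda_{\kappa,1}\to N\omega_N/4$ as $\kappa\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first item follows from the identities $(z^{-\nu}I_\nu)'=z^{-\nu}I_{\nu+1}$, $(z^{-\nu}K_\nu)'=-z^{-\nu}K_{\nu+1}$ and $I_{\nu+1}K_\nu+I_\nu K_{\nu+1}=1/z$. The second and fourth follow from $K_\nu(z)\sim\sqrt{\pi/2z}\,e^{-z}$ and $I_{N/2}(z)\sim e^z/\sqrt{2\pi z}$ as $z\to\infty$.

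For the third, $F(z)=z^{-N/2}J_{N/2}(r_0z)$ is entire of exponential type, is bounded on $\R$, and has only real zeros. For such a function \cite[Ch.~III.G]{Koosis},
\[
\log|F(i\kappa)|=\int\log|F|\dd\varpi_\kappa+\kappa\limsup_{y\to\infty}\frac{\log|F(iy)|}{y}.
\]
Here $|F(iy)|=y^{-N/2}I_{N/2}(r_0y)$, so the upper limit is $r_0$. It remains to use $w_{N,r_0}(s)=N\omega_Nr_0^N|s|^{N-1}F(s)^2$ and $\int\log|s|\dd\varpi_\kappa(s)=\log\kappa$.
\end{proof}

\subsection{Localization}

We need the localization theorem only for the distance from a point.

\begin{theorem}[\cite{CM17,CM20}]\label{th:loc}
For every $y\in X$ there are a probability space $(Q,\mathfrak q)$, unit speed minimizing geodesics $\gamma_q:[0,r(q))\to X$ starting at $y$, and densities $h_q\ge0$ with $h_q^{1/(N-1)}$ concave on $(0,r(q))$, such that
\[
\int_Xg\dd\mm=\int_Q\int_0^{r(q)}g(\gamma_q(t))\,h_q(t)\dd t\dd\mathfrak q(q)
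\]
for every nonnegative Borel function $g$.
\end{theorem}

We extend $h_q$ by zero. By concavity, $h_q(t)/t^{N-1}$ is then nonincreasing on $(0,\infty)$. Two consequences will be used.

First, suppose a Borel set $T$ contains every geodesic from $y$ to a point of $T$. Then it meets each ray in an initial interval, and therefore
\begin{equation}\label{eq:star}
\mm(T\cap B(y,r))\le r^N\mm(T\cap B(y,1))\qquad\forall\,r\ge1 .
\end{equation}

Second, for a real Lipschitz function $\zeta$,
\begin{equation}\label{eq:deriv}
(\nabla\sfd_y\cdot\nabla\zeta)(\gamma_q(t))=(\zeta\circ\gamma_q)'(t)\qquad\text{for $\mathfrak q$-a.e.\ $q$ and $h_q\dd t$-a.e.\ $t$}.
\end{equation}
Indeed, by (F1) we have $|\nabla\sfd_y|=1$ and $|1+\varepsilon(\zeta\circ\gamma_q)'|\le|\nabla\sfd_y+\varepsilon\nabla\zeta|\circ\gamma_q$ a.e., for all rational $\varepsilon$. Square this and let $\varepsilon\to0$ from both sides.

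\section{Proof of the comparison theorem}

We begin with the inequality on a single ray.

\begin{theorem}\label{th:1d}
Let $h\ge0$ be locally integrable on $[0,\infty)$, with $h(t)/t^{N-1}$ nonincreasing, and let $\varphi=\varphi_{\kappa,r_0}$. For every Lipschitz $\zeta\ge0$ with bounded support,
\begin{equation}\label{eq:1d}
\int_0^\infty(\varphi'\zeta'+\kappa^2\varphi\zeta)\,h\dd t\le\int_0^{r_0}\zeta\,h\dd t .
\end{equation}
If $h=ct^{N-1}$ on $(0,\infty)$, equality always holds. Conversely, if equality holds for $\zeta(t)=(j-t)_+$ for all $j\in\mathbb N$, then $h$ has this form.
\end{theorem}

\begin{proof}
For $a>0$, the set $\{h/t^{N-1}>a\}$ is an interval with endpoints $0$ and $s(a)\in[0,\infty]$. Hence $h(t)=t^{N-1}\int_0^\infty\chi_{\{t<s(a)\}}\dd a$ for a.e.\ $t$. Integrating by parts and using \eqref{eq:ode},
\[
\int_0^{s}\big(\chi_{[0,r_0)}\zeta-\varphi'\zeta'-\kappa^2\varphi\zeta\big)t^{N-1}\dd t=s^{N-1}|\varphi'(s)|\zeta(s)\ge0,
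\]
where the middle expression is read as $0$ for $s=\infty$. Take $s=s(a)$ and integrate in $a$ to get \eqref{eq:1d}. Since $\varphi'<0$ on $(0,\infty)$, equality for all the functions $(j-t)_+$ forces $s(a)\in\{0,\infty\}$ for a.e.\ $a$. This means that $h/t^{N-1}$ is constant, and in that case equality holds for every $\zeta$.
\end{proof}

Localization turns this into a lower bound for the resolvent.

\begin{proposition}\label{prop:res}
Let $y\in X$ and $\varphi=\varphi_{\kappa,r_0}$. Then $\varphi(\sfd_y)\in W^{1,2}(X)$ and
\begin{equation}\label{eq:sub}
\E(\varphi(\sfd_y),\zeta)+\kappa^2\int\varphi(\sfd_y)\zeta\dd\mm\le\int_{B(y,r_0)}\zeta\dd\mm\qquad\forall\,\zeta\in W^{1,2}(X),\ \zeta\ge0 .
\end{equation}
Consequently $(H+\kappa^2)^{-1}\chi_{B(y,r_0)}\ge\varphi(\sfd_y)$ $\mm$-a.e.
\end{proposition}

\begin{proof}
The function $\varphi(\sfd_y)$ is in $W^{1,2}$ because $\varphi$ and $\varphi'$ decay exponentially and the volume grows polynomially. By density it suffices to prove \eqref{eq:sub} for Lipschitz $\zeta\ge0$ with bounded support. By Theorem \ref{th:loc} and \eqref{eq:deriv}, it is then the integral over $Q$ of \eqref{eq:1d}, applied to $h_q$ and $\zeta\circ\gamma_q$.

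Let $u=(H+\kappa^2)^{-1}\chi_{B(y,r_0)}$ and $\zeta=(\varphi(\sfd_y)-u)_+$. Subtracting the weak equation of $u$ from \eqref{eq:sub} gives $\E(\zeta,\zeta)+\kappa^2\|\zeta\|_2^2\le0$. So $\zeta=0$.
\end{proof}

The next two results use no curvature assumption. The first is an Agmon-type estimate. Its point is that the right-hand side is exactly the harmonic function \eqref{eq:P}.

\begin{lemma}\label{lem:agmon}
Let $f\in L^2(X)$ vanish outside $B(x_0,R)$, and let $\rho=(\sfd_{x_0}-R)_+$. Let $k=\xi+i\eta$ with $0<\delta<\eta$, and let $u_k=(H-k^2)^{-1}f$. Then
\begin{equation}\label{eq:agmon}
\Big(1-\frac{\delta}{2\eta}\Big)\,2\delta|k|^2\int e^{2(\eta-\delta)\rho}|u_k|^2\dd\mm\le P_f(k).
\end{equation}
\end{lemma}

\begin{proof}
Put $u=u_k$, $\alpha=\eta-\delta$ and $\psi=e^{2\alpha\min(\rho,L)}$ with $L>0$. The function $\psi$ is bounded and Lipschitz, satisfies $|\nabla\psi|\le2\alpha\psi$, and equals $1$ where $f\ne0$. Testing the equation with $\psi u$,
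\[
\int\psi|\nabla u|^2+\int\bar u\,\nabla u\cdot\nabla\psi-k^2\int\psi|u|^2=\int f\bar u .
\]
Multiply by $\bar k$ and take imaginary parts. Since $\Im\bar k=-\eta$, $\Im(\bar kk^2)=\eta|k|^2$ and $\Im(\bar k\int f\bar u)=-P_f(k)$, we obtain
\begin{align*}
\eta\int\psi\big(|\nabla u|^2+|k|^2|u|^2\big)
&=P_f(k)+\Im\Big(\bar k\int\bar u\,\nabla u\cdot\nabla\psi\Big)\\
&\le P_f(k)+\int\psi\Big(\eta|\nabla u|^2+\frac{\alpha^2}{\eta}|k|^2|u|^2\Big).
\end{align*}
The last step uses $2\alpha|k||u||\nabla u|\le\eta|\nabla u|^2+\alpha^2|k|^2|u|^2/\eta$. Now $\eta-\alpha^2/\eta=2\delta(1-\delta/2\eta)$, and we let $L\to\infty$.
\end{proof}

\begin{theorem}\label{th:crit}
Let $f_1,\dots,f_M\in L^2(X)$ vanish outside $B(x_0,R)$, let $\rho=(\sfd_{x_0}-R)_+$, and let $\kappa>0$. Set $u_j=(H+\kappa^2)^{-1}f_j$, and for $0<\delta<\kappa$ define the matrix
\[
(\mathbf G_\delta)_{ij}:=2\delta\kappa^2\int e^{2(\kappa-\delta)\rho}\,u_j\bar u_i\dd\mm .
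\]
Then
\begin{equation}\label{eq:crit}
\limsup_{\delta\downarrow0}\log\det\mathbf G_\delta\le\int_\R\log\det\Big(\frac\pi2\mathbf W(\xi)\Big)\dd\varpi_\kappa(\xi).
\end{equation}
\end{theorem}

The integral is well defined in $[-\infty,\infty)$, because $\mathbf W$ is integrable.

\begin{proof}
\textbf{Step 1.} Subharmonicity. Fix $0<\delta<\varepsilon<\kappa$. For $\Im k>\delta$, let
\[
A_j(k):=\sqrt{2\delta}\;k\,e^{-(ik+\delta)\rho}\,(H-k^2)^{-1}f_j .
\]
By Lemma \ref{lem:agmon}, $A_j(k)\in L^2(X)$ and $\|A_j(k)\|_2^2\le2\|f_j\|_2^2/\delta$. If $\rho$ is replaced by $\min(\rho,L)$, we get holomorphic $L^2$-valued functions. These obey the same bound and converge to $A_j(k)$ as $L\to\infty$. So $A_j$ is holomorphic.

Let $\mathbf G_\delta(k)$ be the Gram matrix with entries $\langle A_j(k),A_i(k)\rangle$, so that $\mathbf G_\delta(i\kappa)=\mathbf G_\delta$. We have
\[
\det\mathbf G_\delta(k)=\|A_1(k)\wedge\dots\wedge A_M(k)\|^2,
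\]
the squared norm of a holomorphic function with values in a Hilbert space. Hence $\log\det\mathbf G_\delta(k)$ is subharmonic (or identically $-\infty$) and bounded above on $\{\Im k>\delta\}$.

Applied to $\sum c_jf_j$, Lemma \ref{lem:agmon} gives $(1-\delta/2\varepsilon)\,\mathbf G_\delta(k)\le\mathbf P(k)$ as Hermitian matrices when $\Im k=\varepsilon$. The Poisson inequality on the half-plane $\{\Im k\ge\varepsilon\}$ therefore yields
\[
\log\det\mathbf G_\delta\le-M\log\Big(1-\frac\delta{2\varepsilon}\Big)+\int\log\det\mathbf P(\xi+i\varepsilon)\dd\varpi_{\kappa-\varepsilon}(\xi).
\]
As $\delta\downarrow0$, the first term on the right tends to zero.

\medskip
\textbf{Step 2.} The limit $\varepsilon\downarrow0$. Let $\tau=\operatorname{tr}\mathbf P$. This harmonic function is bounded on $\{\Im k\ge\varepsilon\}$, so $\int\tau(\xi+i\varepsilon)\dd\varpi_{\kappa-\varepsilon}=\tau(i\kappa)$. Since $\det\mathbf P\le\tau^M$, for every $L>1$ we have
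\[
\log\det\mathbf P\le\min\{\log\det\mathbf P,\,M\log L\}+M\tau/L .
\]
The minimum is bounded above. Moreover $\mathbf P(\xi+i\varepsilon)\to\frac\pi2\mathbf W(\xi)$ a.e., and the densities of the probability measures $\varpi_{\kappa-\varepsilon}$ converge pointwise to that of $\varpi_\kappa$. By Fatou's lemma,
\[
\limsup_{\varepsilon\downarrow0}\int\log\det\mathbf P(\xi+i\varepsilon)\dd\varpi_{\kappa-\varepsilon}\le\int\log\det\Big(\frac\pi2\mathbf W\Big)\dd\varpi_\kappa+\frac{M\tau(i\kappa)}L .
\]
Letting $L\to\infty$ gives \eqref{eq:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comp}]
Apply Theorem \ref{th:crit} with $M=1$, $R=r_0$ and $f=\chi_{B(x_0,r_0)}$. By Proposition \ref{prop:res}, $u=(H+\kappa^2)^{-1}f\ge\varphi(\sfd_{x_0})$. Fix $\varepsilon\in(0,1)$. By item 2 of Proposition \ref{prop:model}, outside a bounded set $B$ we have
\[
N\omega_N\kappa^2e^{2\kappa\rho}u^2\ge(1-\varepsilon)\Lambda_{\kappa,r_0}(1+\sfd_{x_0})^{1-N}.
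\]
As $\rho\le\sfd_{x_0}$, it follows that $\mathbf G_\delta\ge(1-\varepsilon)\Lambda_{\kappa,r_0}\,\mu_\delta(X\setminus B)$. By Lemma \ref{lem:abel},
\begin{equation}\label{eq:lower}
\liminf_{\delta\downarrow0}\mathbf G_\delta\ge\Lambda_{\kappa,r_0}\,\AVR .
\end{equation}
Combining this with \eqref{eq:crit} and item 3 of Proposition \ref{prop:model},
\[
\int\log\Big(\frac\pi2w_f\Big)\dd\varpi_\kappa\ge\log\AVR+\int\log\Big(\frac\pi2w_{N,r_0}\Big)\dd\varpi_\kappa .
\]
Both densities are even, so this is \eqref{eq:comp}.
\end{proof}

We turn to the equality case.

\begin{theorem}[Rigidity]\label{th:rigid}
In the setting of Theorem \ref{th:comp}, equality holds in \eqref{eq:comp} for some $r_0,\kappa>0$ if and only if
\begin{equation}\label{eq:cone}
\mm(B(x_0,r))=\AVR\,\omega_Nr^N\qquad\forall\,r>0 .
\end{equation}
In that case it holds for all $r_0,\kappa>0$.
\end{theorem}

By \cite{DPG}, condition \eqref{eq:cone} means that $X$ is a metric measure cone with vertex $x_0$. For an $n$-manifold with its volume measure and $N=n$, it forces $\AVR=1$, so the manifold is $\R^n$.

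\begin{proof}
Keep the notation of the previous proof and let $v=u-\varphi(\sfd_{x_0})\ge0$. By \eqref{eq:sub},
\begin{equation}\label{eq:super}
\E(v,\zeta)+\kappa^2\int v\zeta\dd\mm\ge0\qquad\forall\,\zeta\in W^{1,2}(X),\ \zeta\ge0 .
\end{equation}

Suppose $v\ne0$. Taking $\zeta=e^{-tH}g$ with $g\ge0$ shows that $e^{-\kappa^2t}\langle e^{-tH}v,g\rangle$ is nonincreasing in $t$. Hence $v\ge e^{-\kappa^2}e^{-H}v$. By (F4), there is $c>0$ with $v\ge c\varphi(\sfd_{x_0})$ a.e.\ on $B(x_0,r_0)$. The function $\zeta=(c\varphi(\sfd_{x_0})-v)_+$ thus vanishes on this ball. Then \eqref{eq:sub} and \eqref{eq:super} give $\E(\zeta,\zeta)+\kappa^2\|\zeta\|_2^2\le0$. So $u\ge(1+c)\varphi(\sfd_{x_0})$ a.e.\ on $X$. The bound \eqref{eq:lower} improves by the factor $(1+c)^2$, and \eqref{eq:comp} is strict.

Equality therefore implies $v=0$, so \eqref{eq:sub} is an equality for all $\zeta$. Choose $\zeta=(j-\sfd_{x_0})_+$ for $j\in\mathbb N$. Theorem \ref{th:1d} gives $h_q=c_qt^{N-1}$ on $(0,\infty)$ for $\mathfrak q$-a.e.\ $q$, and \eqref{eq:cone} follows.

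Conversely, assume \eqref{eq:cone}. The functions $r\mapsto r^{-N}\int_0^rh_q\dd t$ are nonincreasing and their integral over $Q$ is constant. So $h_q=c_qt^{N-1}$ for $\mathfrak q$-a.e.\ $q$. Then \eqref{eq:sub} is an equality, and $(H+\kappa^2)^{-1}f=\varphi_{\kappa,r_0}(\sfd_{x_0})$ for every $\kappa>0$. Thus $\langle(H+\kappa^2)^{-1}f,f\rangle$ is $\AVR$ times the same quantity in the model. By uniqueness of the Stieltjes transform, $\sigma_f=\AVR\,w_{N,r_0}\dd s$.
\end{proof}

\subsection{Consequences}

We first compute the multiplicity. We place sources at several points, chosen so that each is strictly the nearest one to a positive fraction of the space at infinity.

\begin{theorem}\label{th:mult}
Let $(X,\sfd,\mm)$ be an $\RCD(0,N)$ space with $\AVR>0$ and essential dimension at least $2$. Then the absolutely continuous part of $-\Delta$ is unitarily equivalent to multiplication by $s^2$ on $L^2((0,\infty);\ell^2)$, and hence to $-\Delta_{\R^n}$ for any $n\ge2$.
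\end{theorem}

\begin{proof}
Since $L^2(X)$ is separable, it suffices to find, for each $M\ge2$, functions $f_1,\dots,f_M$ with $\det\mathbf W>0$ a.e. Fix $x_0$, and let $\theta=\AVR$ and $S=\{\sfd_{x_0}=1\}$. For $y\in S$ and $\ell\ge0$, set
\[
T(y,\ell):=\{x\in X:\ 1+\sfd_y(x)-\sfd_{x_0}(x)\le\ell\}.
\]

\textbf{Step 1.} The sets $T(y,\ell)$ have small density. We claim that
\[
\beta(\ell):=\omega_N^{-1}\sup_{y\in S}\mm\big(T(y,\ell)\cap B(y,1)\big)\longrightarrow0\qquad\text{as }\ell\downarrow0 .
\]
Otherwise there are $\ell_i\to0$ and $y_i\to y\in S$ for which these measures stay bounded away from zero. For large $i$,
\[
T(y_i,\ell_i)\cap B(y_i,1)\subset T(y,\ell_i+\sfd(y_i,y))\cap\overline B(y,2).
\]
Hence the compact set $T(y,0)\cap\overline B(y,2)$ has positive measure. But each of its points is reached by a geodesic from $x_0$ that extends one fixed geodesic from $x_0$ to $y$. By (F2) the set lies in a single geodesic segment, which contradicts (F3).

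By the triangle inequality, $T(y,\ell)$ contains every geodesic from $y$ to one of its points. So \eqref{eq:star} and Lemma \ref{lem:abel} give
\begin{equation}\label{eq:small}
\limsup_{\delta\downarrow0}\mu_\delta(T(y,\ell))\le\beta(\ell).
\end{equation}

\textbf{Step 2.} Choice of the sources. Fix $\ell>0$ with $\beta(2\ell)<\theta/(2M^2)$, and a finite $\ell$-net $Y\subset S$. If $\sfd_{x_0}(x)\ge1$, a geodesic from $x_0$ to $x$ crosses $S$ within distance $\ell$ of some $y\in Y$, and then $x\in T(y,\ell)$. Order $Y$, and let $y(x)$ be the first element with $x\in T(y(x),\ell)$. For $\mathbf y\in Y^M$, put
\[
E_j(\mathbf y):=T(y_j,\ell)\setminus\bigcup_{i\ne j}T(y_i,2\ell).
\]
Consider the tuples $(x_1,\dots,x_M)\in\{\sfd_{x_0}\ge1\}^M$. Their total $\mu_\delta^{\otimes M}$-measure is $\theta^M+o(1)$. By Fubini's theorem and \eqref{eq:small}, those with $x_j\in T(y(x_i),2\ell)$ for some $i\ne j$ have measure at most $\theta^M/2+o(1)$. Every other tuple lies in $\prod_jE_j(\mathbf y)$ with $y_i=y(x_i)$. Therefore
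\[
\sum_{\mathbf y\in Y^M}\prod_{j=1}^M\mu_\delta(E_j(\mathbf y))\ge\frac{\theta^M}2-o(1).
\]
The sum is finite and the factors are bounded. So there are $\mathbf y$, a constant $a>0$ and a sequence $\delta\downarrow0$ along which $\mu_\delta(E_j)\ge a$ for all $j$, where $E_j=E_j(\mathbf y)$. From now on $\delta$ runs through this sequence. By construction,
\begin{equation}\label{eq:sep}
\sfd_{y_i}\ge\sfd_{y_j}+\ell\quad\text{on }E_j,\qquad i\ne j .
\end{equation}

\textbf{Step 3.} The Gram matrix. Let $f_j=\chi_{B(y_j,1)}$, $u_j=(H+\kappa^2)^{-1}f_j$ and $\rho_j=(\sfd_{y_j}-1)_+$, with $\kappa$ to be chosen. Note that $\rho_j\le\sfd_{x_0}$. Define
\[
\|g\|_{j,\delta}^2:=2\delta\kappa^2\int_{E_j}e^{2(\kappa-\delta)\rho_j}|g|^2\dd\mm .
\]
Proposition \ref{prop:res} gives $u_j\ge\varphi_{\kappa,1}(\sfd_{y_j})$. Arguing as for \eqref{eq:lower},
\[
\liminf_\delta\|u_j\|_{j,\delta}^2\ge a\Lambda_{\kappa,1}.
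\]
Let $i\ne j$. By \eqref{eq:sep}, $\rho_j\le\rho_i-\ell$ on $E_j\setminus B(y_j,1)$, and the ball $B(y_j,1)$ contributes $O(\delta)$. Lemma \ref{lem:agmon} with centre $y_i$ then gives
\[
\limsup_\delta\|u_i\|_{j,\delta}^2\le e^{-2\kappa\ell}P_{f_i}(i\kappa)\le\kappa^{-1}e^{-2\kappa\ell}\,\mm(B(x_0,2)).
\]
The numbers $a$ and $\ell$ do not depend on $\kappa$, and $\Lambda_{\kappa,1}$ decays only like $\kappa^{-2}$. So we can fix $\kappa$ large and find $b>0$ such that, for small $\delta$,
\[
\|u_j\|_{j,\delta}\ge2b,\qquad\|u_i\|_{j,\delta}\le b/M\quad(i\ne j).
\]
Given $c\in\mathbb C^M$, choose $j$ with $|c_j|$ maximal. Then $\|\sum_ic_iu_i\|_{j,\delta}\ge b|c_j|\ge b|c|/\sqrt M$.

Now apply Theorem \ref{th:crit} with $R=2$. Since $\rho_j\le\rho+2$, we have $c^*\mathbf G_\delta c\ge e^{-4\kappa}b^2|c|^2/M$ for all $c$. The left side of \eqref{eq:crit} is thus greater than $-\infty$, and $\det\mathbf W>0$ a.e.
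\end{proof}

\begin{remark}
The assumption on the dimension cannot be dropped: the model space has $\AVR=1$ and simple spectrum.
\end{remark}

When the volume grows linearly, the lower bound of Proposition \ref{prop:res} is too weak. We use instead the model function centred at a point that tends to infinity.

\begin{theorem}\label{th:linear}
Let $(X,\sfd,\mm)$ be a non-compact $\RCD(0,N)$ space with
\[
\liminf_{r\to\infty}r^{-1}\mm(B(x_0,r))<\infty .
\]
Then $\int\log w_{x_0,1}\dd\varpi_1>-\infty$. In particular, the absolutely continuous spectrum of $-\Delta$ is $[0,\infty)$.
\end{theorem}

\begin{proof}
Let $f=\chi_{B(x_0,1)}$, $V=\mm(B(x_0,1))$ and $u=(H+1)^{-1}f\ge0$. By Lemma \ref{lem:agmon}, $e^{\alpha'\sfd_{x_0}}u\in L^2(X)$ for every $\alpha'<1$.

Fix $\alpha\in(0,1)$ and let $\varphi=\varphi_{\alpha,1}$. Take $y\in X$ and set $t=\sfd_{x_0}(y)$. Test the equation of $u$ with $\varphi(\sfd_y)$, and use \eqref{eq:sub} with parameter $\alpha$ and $\zeta=u$. Since $\varphi$ is decreasing, this gives
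\begin{equation}\label{eq:far}
V\varphi(t+1)\le\int f\varphi(\sfd_y)\dd\mm\le(1-\alpha^2)\int u\,\varphi\big((t-\sfd_{x_0})_+\big)\dd\mm+\int_{B(y,1)}u\dd\mm .
\end{equation}
Divide by $\varphi(t)$ and let $t\to\infty$. By item 2 of Proposition \ref{prop:model}, $\varphi(t+1)/\varphi(t)\to e^{-\alpha}$, and for $s\ge0$,
\[
\frac{\varphi((t-s)_+)}{\varphi(t)}\to e^{\alpha s},\qquad\frac{\varphi((t-s)_+)}{\varphi(t)}\le C(1+s)^{(N-1)/2}e^{\alpha s}.
\]
The decay of $u$ and the polynomial volume growth justify dominated convergence. They also show that the last term of \eqref{eq:far} is $O(e^{-\alpha't})$ for every $\alpha'<1$, hence $o(\varphi(t))$. We conclude that
\[
e^{-\alpha}V\le(1-\alpha^2)\int u\,e^{\alpha\sfd_{x_0}}\dd\mm .
\]
Take $\alpha=1-2\delta$ with $\delta<1/2$. By the Cauchy--Schwarz inequality,
\[
\frac{V^2}{16e^2\delta^2}\le\int u^2e^{2(1-\delta)\sfd_{x_0}}\dd\mm\cdot\int e^{-2\delta\sfd_{x_0}}\dd\mm .
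\]
Choose $r_j\to\infty$ with $\mm(B(x_0,r_j))\le Cr_j$, and let $\delta=1/r_j$. By Bishop--Gromov,
\[
\int e^{-2\delta\sfd_{x_0}}\dd\mm\le\mm(B(x_0,r_j))\int_0^\infty2e^{-2s}\max(1,s^N)\dd s\le\frac{C'}\delta .
\]
Apply Theorem \ref{th:crit} with $M=R=\kappa=1$. Since $\sfd_{x_0}\le\rho+1$, we get $\mathbf G_\delta\ge V^2/(8e^4C')$ along this sequence, and the claim follows from \eqref{eq:crit}.
\end{proof}

Theorems \ref{th:mult} and \ref{th:linear}, applied with $N=n$, prove Theorem \ref{th:main}.

\section{Geometric applications}\label{sec:appl}

Theorem \ref{th:mult} covers spaces with irregular geometry at infinity. These include manifolds with non-unique tangent cones at infinity \cite{CN}, manifolds of infinite topological type \cite{Menguy}, and the Calabi--Yau metrics on $\mathbb C^n$ with singular tangent cones constructed in \cite{Li,Sz}. It also covers the Neumann Laplacian of any convex domain in $\R^n$, $n\ge2$, that contains an open cone.

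The comparison is also quantitative. Every set of frequencies of positive Lebesgue measure carries a definite amount of spectral mass, uniformly over the whole class.

\begin{proposition}
There is $c_n>0$ with the following property. Let $(M,g)$ be a complete $n$-manifold with $\mathrm{Ric}\ge0$ and $\AVR>0$, let $x_0\in M$, and let $A\subset(0,\infty)$ be a Borel set with $a:=\frac2\pi\int_A\frac{\mathrm ds}{1+s^2}>0$. Then
\[
\int_Aw_{x_0,1}(s)\dd s\ge a\,(c_n\AVR)^{1/a}.
\]
\end{proposition}

\begin{proof}
Let $w=w_{x_0,1}$, and let $\mathrm d\varpi=\frac2\pi(1+s^2)^{-1}\dd s$, a probability measure on $(0,\infty)$. Theorem \ref{th:comp} gives $\int\log w\dd\varpi\ge\log\AVR-C_n$. On the complement of $A$,
\[
\int_{A^c}\log w\dd\varpi\le\int w\dd s\le\mathrm{vol}(B(x_0,1))\le\omega_n .
\]
On $A$, Jensen's inequality gives $\int_A\log w\dd\varpi\le a\log\big(a^{-1}\int_Aw\dd s\big)$. The claim follows with $c_n=e^{-C_n-\omega_n}$.
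\end{proof}

\begin{remark}
In an unwarped gravitational vacuum, the squared masses of the spin-2 Kaluza--Klein modes are given by the spectrum of the Laplacian on the internal space; see \cite[Sec.~4]{DDMT}. If that space is complete and Ricci-flat with Euclidean volume growth, Theorem \ref{th:main} shows that these modes contain a gapless continuum of infinite multiplicity.
\end{remark}

\end{document}
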